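\documentclass{article}
\usepackage{amssymb,amsmath}

\begin{document}

\def\R{{\mathbb R}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\phi{\varphi}
\def\kappa{\varkappa}
\def\Gms{{\rm Gms}_\infty}
\def\Ams{{\rm Ams}_\infty}
\def\Aut{{\rm Aut}_2}
\def\GL{{\rm GL}}
\def\GLO{{\rm GLO}(\infty)}
\def\OO{{\rm O}}
\def\e{{\rm e}}
\def\bs{{\mathbf s}}
\def\la{\langle}
\def\ra{\rangle}
\def\sub#1{\medskip\par{\bf #1}}
\def\stm#1{\smallskip\par{\sc #1}}
\def\sect#1{\bigskip\par{\large\bf #1}\par}
\def\qed{\hfill$\square$\par}

\begin{center}
{\Large\bf Unitary representations of the groups of symmetries
of Poisson and Gaussian measures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

{\sc Abstract.}
{\footnotesize
The Poisson measure is quasiinvariant under a group $\Gms$ of transformations
of the underlying measure space. The Gaussian measure is quasiinvariant under
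a completion $\GLO$ of $\GL(\infty,\R)$. We classify the irreducible unitary
representations of both groups and show that the groups have type I.

An irreducible representation of $\Gms$ is the product of a continuous
tensor product of Poisson representations and a finite tensor. Its parameters
are a measure on $\R$, a real number, and finitely many Young diagrams placed
at points of $\R$. An irreducible representation of $\GLO$ is a component of
a finite tensor product of Gaussian representations. The latter statement is
Olshanski's conjecture for the pair $(\GL(\infty,\R),\OO(\infty))$.}

\sub{0.0. Notation and terminology.}
A {\it representation} is a strongly continuous unitary representation in a
separable Hilbert space. Inner products are linear in the first argument.
A group has {\it type I} if each of its factor representations is a multiple
of an irreducible one.

We write $\R^*$ for the positive reals under multiplication, and $(M,\mu)$ for
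a Lebesgue space with a continuous infinite measure. A subset of $M$ is
{\it large} if its measure is infinite. The {\it density} of a bijection $g$
leaving $\mu$ quasiinvariant is
$$p_g=dg_*\mu/d\mu,\qquad\text{so that}\quad p_{gh}=p_g\cdot(p_h\circ g^{-1}).$$

\sub{0.1. Groups.}
Three groups are attached to the Poisson measure on configurations in $M$.

--- $\Gms$ consists of the $g$ with $p_g-1\in L^1$. A sequence $g_n$ converges
to $g$ if $p_{g_n}-p_g\to0$ in $L^1$ and
$p_{g_n}^{1/2}\,f\circ g_n^{-1}\to p_g^{1/2}\,f\circ g^{-1}$ in $L^2$ for all
$f\in L^2(M)$.

--- $\Ams$ is its subgroup of measure preserving maps.

--- $\Aut$ is defined as $\Gms$, with $p_g^{1/2}-1\in L^2$ in place of
$p_g-1\in L^1$, and with the corresponding convergence.

The Poisson measure is quasiinvariant under $\Gms$ (\cite{VGG}, \cite{Ner1}),
and $\Aut$ is the largest group of transformations of $M$ with this property
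(\cite{Tak}, \cite{DKR}).

\smallskip

Three other groups are attached to the standard Gaussian measure $\gamma$ on
$\R^\infty$.

--- $\GL(\infty)$ is the inductive limit of the groups $\GL(n,\R)$.

--- $\OO(\infty)$ is its subgroup of orthogonal matrices.

--- $\GLO$ consists of the invertible operators $g$ in the real $\ell^2$ such
that $g^tg-1$ is Hilbert--Schmidt. Convergence means strong convergence of $g$
together with Hilbert--Schmidt convergence of $g^tg$. This is the natural group
of linear symmetries of $\gamma$, see \cite{Sha}, \cite{Ner2}.

Let $\OO_{>n}\subset\OO(\infty)$ be the stabilizer of the first $n$ basis
vectors. A representation of $\GL(\infty)$ is {\it admissible} if the vectors
fixed by some $\OO_{>n}$ are dense.

\sub{0.2. The problem.}
A quasiinvariant action with Radon--Nikodym derivative $D_g$ gives the
representations
\begin{equation}
F\mapsto D_g^{1/2+is}\,F\circ g^{-1},\qquad s\in\R. \tag{1}
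\end{equation}
In \cite{Ner3}, Neretin extended the Poisson action of $\Gms$ to a semigroup of
polymorphisms, by a formula of matching summation. The prototype was Nelson's
work \cite{Nel} on the Gaussian measure. Both belong to a wider program
\cite{Ols}, \cite{Ner2}: to describe all the representations of a large group,
together with their extensions to a semigroup.

For the measure preserving subgroups the representations are known, and they
are tensors. For the full groups of symmetries, the natural question is whether
the construction (1) and tensor operations give everything. We prove that they
do.

\sub{0.3. Poisson representations.}
For $s\in\R$, let $\Gms$ act in $L^2(M)$ by
$T_s(g)f=p_g^{1/2+is}f\circ g^{-1}$. For a Young diagram $\lambda$ with $k$
boxes, let $T_s^\lambda$ be the part of $T_s^{\otimes k}$ cut out by the Young
symmetrizer.

Call a finite positive measure $\sigma$ on $\R$ {\it regular} if
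$$\int(e^{isu}-1)\,d\sigma(s)=O(|u|),\qquad u\to0.$$
For such $\sigma$ (possibly zero) and $c\in\R$, put
\begin{gather}
\psi(t)=\int\Bigl(t^{1/2+is}-\frac{1+t}2\Bigr)d\sigma(s)+ic(t-1), \tag{2}\\
\Phi(g)=\exp\int_M\psi(p_g)\,d\mu. \tag{3}
\end{gather}
Regularity is equivalent to an estimate $|\psi(t)|\le C|t-1|$ for all $t>0$.
The function $\Phi$ is positive definite (see 1.6). Denote the corresponding
cyclic representation by $U_{\sigma,c}$.

\stm{Example.} Let $\sigma=a\delta_s$, $c=-as$. Then $\Phi$ is the matrix
element of the constant function in the representation (1) for the Poisson
measure of intensity $a\mu$. Addition of parameters multiplies the functions
$\Phi$. So, up to a character, $U_{\sigma,c}$ is a continuous tensor product of
Poisson representations.

\sub{0.4. Gaussian representations.}
For $g\in\GL(\infty)$, the derivative $dg_*\gamma/d\gamma$ is
$$D_g(x)=|\det g|^{-1}\exp\Bigl\{-\tfrac12\sum_j\bigl((g^{-1}x)_j^2-x_j^2\bigr)\Bigr\}.$$
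Let $m\ge0$, $\bs=(s_1\le\dots\le s_m)\in\R^m$, $\beta\in\R$. In
$L^2(\gamma^m)$ put
$$R_{\bs,\beta}(g)F(x^1,\dots,x^m)=|\det g|^{i\beta}
\prod_{a=1}^m D_g(x^a)^{1/2+is_a}\,F(g^{-1}x^1,\dots,g^{-1}x^m).$$
Let $\OO(\bs)$ be the centralizer of ${\rm diag}(\bs)$ in $\OO(m)$. It is a
product of orthogonal groups, one for each value of $s_a$. It acts on the index
$a$ and commutes with $R_{\bs,\beta}$. For an irreducible representation
$\lambda$ of $\OO(\bs)$, denote by $R_{\bs,\beta,\lambda}$ the representation of
$\GL(\infty)$ in ${\rm Hom}_{\OO(\bs)}(\lambda,L^2(\gamma^m))$.

\sub{0.5. The results of the paper.}

\stm{Theorem A.} a) {\it The representations
\begin{equation}
U_{\sigma,c}\otimes T_{s_1}^{\lambda_1}\otimes\dots\otimes T_{s_r}^{\lambda_r}
\tag{4}
\end{equation}
of $\Gms$ are irreducible and pairwise inequivalent. Here $\sigma$ is regular,
$c\in\R$, $r\ge0$, $s_1<\dots<s_r$, and the diagrams $\lambda_i$ are nonempty.}

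b) {\it Every factor representation of $\Gms$ is a multiple of one of them.}

\stm{Theorem B.} a) {\it The representations $R_{\bs,\beta,\lambda}$ are
admissible, irreducible and pairwise inequivalent.}

b) {\it Every admissible factor representation of $\GL(\infty)$ is a multiple
of one of them.}

\stm{Corollary C.} {\it The groups $\Aut$ and $\GLO$ have type {\rm I}.
The irreducible representations of $\Aut$ are the representations {\rm(4)} with
$$\int s^2\,d\sigma(s)<\infty,\qquad c=-\int s\,d\sigma(s).$$
The irreducible representations of $\GLO$ are the $R_{\bs,0,\lambda}$.}

\sub{0.6. Earlier work.}
The new statements are Theorem A.b, Theorem B.b, and Corollary C.

The representations $U_{\sigma,c}$ come from Araki's construction \cite{Ara}.
Products of Poisson representations and tensors were studied for diffeomorphism
groups by Vershik, Gelfand and Graev \cite{VGG}. Spherical functions, which
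form the case $r=0$ of (4), were studied by Ismagilov \cite{Ism}, and we do not
claim 1.5 as new. We use Neretin's classification \cite{Ner1} of the
representations of $\Ams$.

Theorem B.a is due to Olshanski \cite{Ols}, who conjectured Theorem B.b. The
conjecture is recorded as unproved in \cite{Ner4}, Section 2. Nessonov
classified the spherical representations of $\GL(\infty)$ \cite{Nes1} and the
admissible representations of complex classical groups \cite{Nes2}. He also
works with spectral measures of abelian unipotent subgroups. The notion of rank
and the use of a Heisenberg subgroup in Section 3 are borrowed from Howe
\cite{How1} and Scaramuzzi \cite{Sca}. Central operators obtained by moving a
group element to infinity are a standard tool of Ismagilov and Olshanski.
We do not treat the other pairs in Olshanski's list.

\sub{0.7. Structure of the paper.}
Section 1 assigns a function (3) to any factor representation of $\Gms$.
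Section 2 computes the matrix elements on the lowest $\Ams$-isotypic level and
proves Theorem A. Section 3 proves Theorem B and is independent of Sections
1--2. Section 4 contains Corollary C and the relation to matching summation.

\sect{1. The spherical function at infinity}

\medskip

In Sections 1--2 we write $G=\Gms$ and $K=\Ams$.

\sub{1.1. Densities.}
Realize $M$ as $[0,\infty)$. For $p>0$ with $p-1\in L^1$, define $m_p\in G$ by
$m_p^{-1}(x)=\int_0^xp$. This element has density $p$ and depends continuously
on $p$. Any element with density $p$ has the form $m_pu$, $u\in K$.

Call $g$ {\it simple} if $p_g$ takes finitely many values. By the above, simple
elements are dense in $G$. The double coset $KgK$ of a simple element is
determined by the measures of the sets $\{p_g=t\}$, $t\ne1$.

For $A\subset M$, let $G_A\subset G$ and $K_A\subset K$ consist of the maps
identical outside $A$. If $A$ is large, the pair $(G_A,K_A)$ is isomorphic to
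$(G,K)$.

\sub{1.2. Levels.}
We need the following result of \cite{Ner1} (see also \cite{Ner2}, VIII.4).

\stm{Theorem.} {\it Every representation of $K$ is a direct sum of irreducible
ones. The irreducible representations are the restrictions of $T_0^\lambda$,
where $\lambda$ runs over all Young diagrams, including the empty one. They are
pairwise inequivalent.}

\smallskip

Let $\pi$ be a representation of $G$ in $H$. As a $K$-module,
$$H=\bigoplus_{k\ge0}H_k,\qquad H_k=L^2(M^k,V_k)^{S_k},$$
where $V_k$ is a representation of the symmetric group $S_k$. We call $H_k$ the
{\it $k$-th level}, and we think of its elements as functions of $k$ particles.
A $K$-intertwiner preserves levels and comes from $S_k$-intertwiners of the
spaces $V_k$.

Let $N_A$ be the operator of the number of particles in $A$. Let $P(A)$ be the
projection onto its kernel. If $A$ is large, the eigenspaces of $N_A$ are the
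levels of $K_A$, and $P(A)H$ is the space of $K_A$-fixed vectors. Hence
{\it for large $A$, both $N_A$ and $P(A)$ commute with $\pi(G_{M\setminus A})$.}

\sub{1.3. Embeddings.}
Let $\iota$ be a measure preserving isomorphism of $M$ onto a subset of $M$.
Pushing the particles forward, we get an isometry $\pi(\iota)$ of $H$ onto
$P(M\setminus\iota M)H$. For $g\in G$, let $g^\iota$ be $\iota g\iota^{-1}$ on
$\iota M$ and the identity elsewhere.

\stm{Lemma.} {\it The operator $\pi(\iota)$ lies in $\pi(K)''$, and
$\pi(\iota)\pi(g)=\pi(g^\iota)\pi(\iota)$.}

\stm{Proof.} Let $g\in G_A$, where $M\setminus A$ is large. Choose $u_n\in K$
equal to $\iota$ on $A\cup[0,n]$. Then $\pi(u_n)\to\pi(\iota)$ strongly, and
$u_ngu_n^{-1}=g^\iota$. This gives the first claim, and the identity for such
$g$. For $g\in K$ the identity is evident. Finally, split $M$ into two large
sets $A$, $B$. Comparing densities, we see that $G=G_AG_BK$. \qed

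\sub{1.4. The function $\Phi$.}

\stm{Proposition.} {\it Let $\pi$ be a factor representation of $G$. There is a
continuous function $\psi$ on $\R^*$, with $|\psi(t)|\le C|t-1|$, such that the
function {\rm(3)} is positive definite and
\begin{equation}
P(A)\pi(g)P(A)=\Phi(g)P(A),\qquad g\in G_A, \tag{5}
\end{equation}
whenever $A$ and $M\setminus A$ are large.}

\stm{Proof.} Take embeddings $\iota$ onto $A$ and $\jmath$ onto $M\setminus A$.
The operator $\pi(\jmath)^*\pi(g^\iota)\pi(\jmath)$ lies in $\pi(G)''$.
By Lemma 1.3 it commutes with each $\pi(h)$, since $g^\iota$ commutes with
$h^\jmath$. So it is a scalar, which we denote by $\Phi(g)$. Two choices of
$(A,\iota,\jmath)$ differ by an element of $K$ and give the same scalar.

The function $\Phi$ is continuous, positive definite and $K$-biinvariant.
For simple $g$ we have $g^\iota\in KgK$. Hence $\Phi(g^\iota)=\Phi(g)$ for
simple $g$, and then for all $g$. This gives (5).

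Let $A$, $B$ and $M\setminus(A\cup B)$ be large, with $A\cap B=\varnothing$.
Let $g\in G_A$, $h\in G_B$, and take a unit vector $\eta\in P(A\cup B)H$. Both
$\eta$ and $\pi(h)\eta$ lie in $P(A)H$. Therefore
$$\Phi(gh)=\la\pi(g)\pi(h)\eta,\eta\ra=\Phi(g)\Phi(h).$$
Consider an element whose density is $t$ on a set of measure $a$ and $1$
elsewhere. The value of $\Phi$ on it is continuous in $(a,t)$ and
multiplicative in $a$. So it equals $e^{a\psi(t)}$ with a continuous $\psi$.
Multiplicativity gives (3) for all simple $g$.

There is $\delta>0$ such that $|\Phi(m_p)-1|\le\frac12$ for
$\|p-1\|_1\le\delta$. Thus $|e^{a\psi(t)}-1|\le\frac12$ for all
$a\le\delta/|t-1|$, whence $|\psi(t)|\le\delta^{-1}|t-1|$. Now the right-hand
side of (3) is continuous on $G$, and (3) holds everywhere. \qed

\sub{1.5. The form of $\psi$.}
Put $\kappa(p,q)=q\,\psi(p/q)$. A change of variable gives
\begin{equation}
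\Phi(h^{-1}g)=\exp\int_M\kappa(p_g,p_h)\,d\mu. \tag{6}
\end{equation}

\stm{Lemma.} {\it The function $\psi$ has the form {\rm(2)}, with a unique
regular $\sigma$ and a unique $c$.}

\stm{Proof.} Apply (6) to densities that are constant on a set of measure $a$
and equal to $1$ elsewhere. We find that the kernel $e^{a\kappa}$ is positive
definite for each $a>0$. Also $\kappa(p,p)=0$. Hence $\kappa$ is Hermitian, and
for each $r>0$ the kernel
$$\kappa_r(p,q)=\kappa(p,q)-\kappa(p,r)-\kappa(r,q)$$
is positive definite. We have $|\kappa(p,q)|\le C|p-q|$. By the
Cauchy--Schwarz inequality, $|\kappa_r(1,q)|^2\le4C^2|1-r|\,|q-r|$. It follows
that $\kappa(1,q)$ has a limit $z$ as $q\to0$.

Let $r\to0$. The kernel $\kappa(p,q)-pz-q\bar z$ is positive definite and
homogeneous of degree 1. By Bochner's theorem it equals
$\sqrt{pq}\int(p/q)^{is}d\sigma(s)$ for a finite positive $\sigma$. Taking
$p=q$, we get $z=-\frac12\sigma(\R)+ic$ with $c$ real. Taking $q=1$, we get (2).
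The estimate of $\psi$ means that $\sigma$ is regular. Finally, $\psi$
determines $\bar z=\psi(0+)$, and hence $c$ and $\sigma$. \qed

\sub{1.6. The representation $U_{\sigma,c}$.}
Now let $\sigma$ be any regular measure. Put
${\cal L}=L^2(M\times\R,\mu\times\sigma)$ and
$$v_t(s)=t^{1/2+is}-1,\qquad b_g(m,s)=v_{p_g(m)}(s),$$
$$T(g)f(m,s)=p_g(m)^{1/2+is}f(g^{-1}m,s).$$
From (2) we obtain $\kappa_1(p,q)=\int v_p\overline{v_q}\,d\sigma$. In
particular, $\|v_t\|^2\le2C|t-1|$. So $g\mapsto b_g$ is a continuous map
$G\to\cal L$. It satisfies $b_{gh}=b_g+T(g)b_h$, and (6) becomes
\begin{equation}
\Phi(h^{-1}g)=\Phi(g)\,\overline{\Phi(h)}\,e^{\la b_g,b_h\ra}. \tag{7}
\end{equation}
Consider the boson Fock space over $\cal L$. Let $\e(f)$ be its exponential
vectors, so that $\la\e(f),\e(f')\ra=e^{\la f,f'\ra}$. By (7), the formula
\begin{equation}
U_{\sigma,c}(g)\,\e(f)=\Phi(g)\,e^{\la f,b_{g^{-1}}\ra}\,\e(T(g)f+b_g) \tag{8}
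\end{equation}
defines a representation of $G$. The matrix element of $\e(0)$ is $\Phi$. The
levels are the symmetric powers of $\cal L$.

\stm{Lemma} (cf.\ \cite{PS}). {\it The vectors $\e(b_g)$ span a dense subspace.}

\stm{Proof.} Take disjoint sets $A_i$ of finite measure and points
$t_l\in\R^*$, finitely many of each. Put $f=\sum z_{il}\,1_{A_i}\otimes v_{t_l}$.
Suppose first that $z_{il}\ge0$ and $\sum_lz_{il}\le1$. Then $f$ is a weak limit
of a bounded sequence $b_{g_n}$: let $p_{g_n}$ equal $t_l$ on a finely
distributed fraction $z_{il}$ of $A_i$, and $1$ elsewhere. The map $\e(\cdot)$
is weakly continuous on bounded sets. So $\e(f)$ lies in the closed span of the
$\e(b_g)$. By analyticity this holds for all complex $z_{il}$.

Since $v_t\to-1$ as $t\to0$, the closed span of the $v_t$ contains all the
functions $t^{is}$. It is therefore $L^2(\sigma)$, and our functions $f$ are
dense in $\cal L$. \qed

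\sect{2. The lowest level. Proof of Theorem A}

\sub{2.1. Tensor representations.}
Let $\Sigma_k=S_k\ltimes(\R^*)^k$. For a representation $\tau$ of $\Sigma_k$ in
$V\ne0$, let $G$ act in $L^2(M^k,V)^{S_k}$ by
$$T_\tau(g)f(m)=\prod_ip_g(m_i)^{1/2}\;
\tau\bigl(p_g(m_1),\dots,p_g(m_k)\bigr)f(g^{-1}m).$$
The group $\Sigma_k$ has type I. Its irreducible representations are indexed by
points $s_1<\dots<s_r$ and nonempty diagrams $\lambda_i$ with $k$ boxes in
total. For these, $T_\tau=\bigotimes T_{s_i}^{\lambda_i}$.

The lowest level of $U_{\sigma,c}\otimes T_\tau$ is
$\e(0)\otimes L^2(M^k,V)^{S_k}$. The compression of the operator of $g$ to this
level is $\Phi(g)T_\tau(g)$. The image of this level under $g$ is
$\e(b_g)\otimes L^2(M^k,V)^{S_k}$. By Lemma 1.6, {\it the lowest level generates
the representation.}

\stm{Lemma.} {\it A nonzero intertwiner
$U_{\sigma,c}\otimes T_\tau\to U_{\sigma',c'}\otimes T_{\tau'}$ exists only if
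$(\sigma,c,k)=(\sigma',c',k')$. In that case, the intertwiners are the
operators $1\otimes L$, where $L$ intertwines $\tau$ and $\tau'$.}

\stm{Proof.} An intertwiner preserves levels and is determined by its
restriction to the lowest one. The same holds for its adjoint. So $k=k'$ if the
intertwiner is nonzero. The restriction is given by a nonzero $S_k$-intertwiner
$L$, and
$$L\,\Phi(g)T_\tau(g)=\Phi'(g)T_{\tau'}(g)\,L.$$
Let $g\in G_A$ with $M\setminus A$ large, and apply this to functions supported
in $(M\setminus A)^k$. We get $\Phi(g)=\Phi'(g)$, so $\psi=\psi'$. Then $L$
intertwines $\tau$ and $\tau'$. The converse is clear. \qed

\smallskip

This proves Theorem A.a.

\sub{2.2. The cutting lemma.}
From now on, $\pi$ is a factor representation and $\Phi$ is its function from
1.4. Let $k$ be minimal with $H_k\ne0$. Put $V=V_k$, and let $P_k$ be the
projection onto $H_k$.

\stm{Lemma.} {\it Let $A$ be large, $g\in G_A$, $\xi\in H_k$. Then}
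$$P(A)\pi(g)\xi=\Phi(g)P(A)\xi.$$

\stm{Proof.} Suppose that $B=M\setminus A$ is large. Write
$\xi=\xi_0+\dots+\xi_k$, where $N_B\xi_j=j\xi_j$. Since $\pi(g)$ commutes with
$N_B$, the vector $P(A)\pi(g)\xi_j$ has $j$ particles in $B$ and none in $A$.
Thus it lies in $H_j$, and it vanishes for $j<k$. The remaining term is
$\xi_k=P(A)\xi$, and (5) applies to it.

In general, take an embedding $\iota$ whose image has a large complement. Apply
the first case to $\iota A$, $g^\iota$, $\pi(\iota)\xi$, and use Lemma 1.3.
\qed

\sub{2.3. Locality.}
Define operators in $H_k$ by
$$\Theta(g)=\Phi(g)^{-1}P_k\pi(g)\big|_{H_k}.$$
They are weakly continuous in $g$. We have $\Theta(g^{-1})=\Theta(g)^*$ and
$\Theta(ugu')=\pi(u)\Theta(g)\pi(u')$ for $u,u'\in K$. Our aim is to show that
$\Theta=T_\tau$ for some $\tau$. For $k=0$ this is Lemma 2.2 with $A=M$. So we
assume $k\ge1$.

Put $Q(B)=P(M\setminus B)$. This is the projection onto the vectors having all
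their particles in $B$.

\stm{Lemma.} {\it Let $M\setminus B$ be large. Then
$\Theta(g)Q(B)=Q(gB)\Theta(g)$, and this operator depends only on the
restriction of $g$ to $B$.}

\stm{Proof.} The sets $A=M\setminus B$ and $gA$ are large. Choose $g_1\in G$
that equals $g$ on $B$ and preserves measure on $A$. Then $g=g_1h$ with
$h\in G_A$, and (3) gives $\Phi(g)=\Phi(g_1)\Phi(h)$.

Let $\xi\in H_k$ and $\eta\in Q(gB)H_k$. The vector $\eta$ is fixed by
$K_{gA}=g_1K_Ag_1^{-1}$. Hence $\pi(g_1^{-1})\eta\in P(A)H$. By Lemma 2.2,
$$\la\pi(g)\xi,\eta\ra=\la P(A)\pi(h)\xi,\pi(g_1^{-1})\eta\ra
=\Phi(h)\la\pi(g_1)Q(B)\xi,\eta\ra.$$
In other words, $Q(gB)\Theta(g)=Q(gB)\Theta(g_1)Q(B)$. This operator depends
only on $g|_B$, and it equals $Q(gB)\Theta(g)Q(B)$. Apply the last equality to
$g^{-1}$ and $gB$, and take adjoints. We obtain
$\Theta(g)Q(B)=Q(gB)\Theta(g)Q(B)$. \qed

\smallskip

The functions $1_{B^k}$ with $\mu(B)<\infty$ generate the algebra of symmetric
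bounded functions on $M^k$. So the lemma shows that
$$\Theta(g)f(m)=\prod_ip_g(m_i)^{1/2}\;c(g,m)f(g^{-1}m),$$
where $c(g,\cdot)$ is a bounded measurable $S_k$-equivariant function with
values in operators in $V$. On $B^k$ it depends only on $g^{-1}|_B$. Also,
$c(ugu',um)=c(g,m)$ for $u,u'\in K$.

Suppose that $p_g=t_i$ on $B_i$, where $B_1,\dots,B_k$ are disjoint sets of
finite positive measure. For $u\in\prod K_{B_i}$ we have $g^{-1}ug\in K$, and
hence $c(g,um)=c(g,m)$. Therefore $c(g,\cdot)$ is constant on
$B_1\times\dots\times B_k$.

This constant depends only on $t=(t_1,\dots,t_k)$. Indeed, let
$(\tilde g,\tilde B_i)$ be other data with the same $t$. Shrink the sets so that
$\mu(B_i)=\mu(\tilde B_i)$. After multiplying $\tilde g$ on both sides by
elements of $K$, we have $\tilde B_i=B_i$ and $\tilde g^{-1}=g^{-1}$ on
$\bigcup B_i$.

Denote the constant by $\tau(t)$. Then
\begin{equation}
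c(g,m)=\tau\bigl(p_g(m_1),\dots,p_g(m_k)\bigr)\qquad\text{for simple }g.
\tag{9}
\end{equation}
The function $\tau$ is $S_k$-equivariant, and $\tau(1)=1$,
$\tau(t^{-1})=\tau(t)^*$. It is weakly continuous, as one sees by taking $g=m_p$
with $p=t_i$ on $[i-1,i)$ and $p=1$ elsewhere.

\sub{2.4. Multiplicativity.}
The operator $\pi(g)$ can create particles. We show that a new particle has a
negligible chance to appear close to an old one.

\stm{Lemma.} $\tau(tt')=\tau(t)\tau(t')$.

\stm{Proof.} Write $M=M'\times[0,1]$, where $M'$ has infinite measure. Let $g$,
$h$ be simple elements acting only on the first factor. It suffices to prove
that $\Theta(gh)=\Theta(g)\Theta(h)$. Indeed, we may choose $p_g=t_i$ and
$p_h\circ g^{-1}=t_i'$ on some disjoint sets $B_i$, and then apply (9).

Cut $[0,1]$ into $n=2^r>k$ equal intervals. This cuts $M$ into $n$ large slices.
Let $C_n$ be the projection onto the vectors having at least two particles in
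some slice. Then $C_n\to0$ strongly. Fix $\xi,\eta\in H_k$ that are annihilated
by $C_n$ for all sufficiently big $n$. Such vectors are dense.

For a set $J$ of at most $k$ slices, let $M_J$ be their union, and put
$Q_J=Q(M_J)$. Write $h=h_Jh^J$, where $h_J\in G_{M_J}$ and
$h^J\in G_{M\setminus M_J}$. Use the same notation for $g$. By Lemma 2.2,
\begin{equation}
Q_J\pi(h)\xi=\Phi(h^J)\,\pi(h_J)Q_J\xi. \tag{10}
\end{equation}
This vector is zero if $|J|<k$. Since $Q_JQ_{J'}=Q_{J\cap J'}$, the vectors (10)
with $|J|=k$ are supported on disjoint sets of configurations.

Put $r_J=(1-P_k)\pi(h_J)Q_J\xi$. This vector has more than $k$ particles in $k$
slices, so it is fixed by $C_n$. Since $|\Phi(h^J)|\ge|\Phi(h)|$, formula (10)
gives
$$\sum_{|J|=k}\|r_J\|^2\le|\Phi(h)|^{-2}\,\|C_n\pi(h)\xi\|^2\longrightarrow0.$$
The same holds for $r_J'=(1-P_k)\pi(g_J^{-1})Q_J\eta$.

Now split $\la\pi(h_J)Q_J\xi,\pi(g_J^{-1})Q_J\eta\ra$ into the contribution of
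$H_k$ and that of the higher levels. By Lemma 2.3,
$$\Phi(g_Jh_J)\la\Theta(gh)Q_J\xi,\eta\ra=
\Phi(g_J)\Phi(h_J)\la\Theta(g)\Theta(h)Q_J\xi,\eta\ra+\la r_J,r_J'\ra.$$
For $|J|=k$, the three values of $\Phi$ do not depend on $J$. They tend to $1$
as $n\to\infty$. Also, $\sum_{|J|=k}Q_J\xi=\xi$. It remains to sum over $J$ and
pass to the limit. \qed

\sub{2.5. End of the proof of Theorem A.}
We have shown that $\tau$, together with the action of $S_k$ in $V$, is a
representation of $\Sigma_k$. By (9) and continuity, $\Theta=T_\tau$. Thus
$$\la\pi(g)\xi,\eta\ra=\Phi(g)\la T_\tau(g)\xi,\eta\ra,\qquad\xi,\eta\in H_k.$$
By Lemma 1.5, these are the matrix elements of $U_{\sigma,c}\otimes T_\tau$ on
its lowest level. Hence the subrepresentation of $\pi$ generated by $H_k$ is
equivalent to $U_{\sigma,c}\otimes T_\tau$.

A subrepresentation of a factor representation is again a factor
representation. By Lemma 2.1, $\tau$ is one as well, so it is a multiple of an
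irreducible representation of $\Sigma_k$. Therefore $\pi$ contains one of the
representations (4) and is a multiple of it. \qed

\sect{3. The Gaussian case. Proof of Theorem B}

\sub{3.1. Shifts.}
Let $\pi$ be an admissible representation of $\GL(\infty)$ in $H$. Denote by
$g^{(d)}$ the block matrix ${\rm diag}(1_d,g)$. Put
$\pi^{(d)}(g)=\pi(g^{(d)})$.

\stm{Lemma.} {\it There is an isometry $W$ that intertwines $\pi$ with
$\pi^{(d)}$ and sends $\OO_{>n}$-fixed vectors to $\OO_{>n+d}$-fixed vectors.}

\stm{Proof.} For an $\OO_{>n}$-fixed $\xi$, put $W\xi=\pi(u)\xi$, where
$u\in\OO(\infty)$ sends $e_i$ to $e_{i+d}$ for $i\le n$. The result does not
depend on $u$ or $n$. For $g\in\GL(n)$ we have $ugu^{-1}=g^{(d)}$. \qed

\smallskip

Let $a_x={\rm diag}(e^x,1,1,\dots)$. For $\OO_{>n}$-fixed $\xi,\eta$, the number
$\la\pi(a_x^{(d)})\xi,\eta\ra$ is the same for all $d\ge n$. So $\pi(a_x^{(d)})$
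has a weak limit $Z(x)$ as $d\to\infty$, and $Z(x)$ is central in
$\pi(\GL(\infty))''$. A Gaussian integration shows that for $R_{\bs,\beta}$ this
limit is the scalar
\begin{equation}
\phi_{\bs,\beta}(x)=e^{i\beta x}\prod_{a=1}^m
e^{-is_ax}(\cosh x-2is_a\sinh x)^{-1/2}. \tag{11}
\end{equation}
The zeros of the entire function $\phi_{\bs,\beta}^{-2}$ determine $\bs$. Hence
$\phi_{\bs,\beta}$ determines $(\bs,\beta)$.

In 3.2--3.6, $\pi$ is an admissible factor representation. Then $Z(x)$ is a
scalar $\phi(x)$. The function $\phi$ is continuous, and $\phi(0)=1$.

\sub{3.2. Rank.}
For $i\ne j$, let $E_{ij}$ be the matrix unit. Define a self-adjoint operator
$Y_{ij}$ by $\pi(1+tE_{ij})=\exp(itY_{ij})$. Let $I$, $J$ be disjoint finite
sets of indices. The operators $Y_{ij}$ with $i\in I$, $j\in J$ commute. Their
joint spectral measure lives on the $I\times J$ matrices.

\stm{Lemma.} {\it For each $r$, either all the minors
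$\det(Y_{ij})_{i\in I,j\in J}$ with $|I|=|J|=r$, $I\cap J=\varnothing$ are zero,
or all of them are injective operators.}

\stm{Proof.} For $|I|,|J|\ge r$, let $\Pi(I,J)$ be the spectral projection of
the set of matrices of rank $\ge r$. Conjugation by $\GL(I)\times\GL(J)$ shows
that the spectral measure is quasiinvariant under the maps $y\mapsto uyv$. If
${\rm rank}\,y\ge r$, a given $r\times r$ minor of $uyv$ is nonzero for almost
all $(u,v)$. By Fubini's theorem, almost every $y$ of rank $\ge r$ has all its
$r\times r$ minors nonzero.

So $\Pi(I,J)$ does not change when $I$ and $J$ are enlarged. Any two pairs can
be compared through a third pair disjoint from both. Hence $\Pi(I,J)$ does not
depend on $(I,J)$. Taking $I$, $J$ far away, we see that it is central.
Therefore it equals $0$ or $1$. \qed

\smallskip

The {\it rank} $m$ of $\pi$ is the supremum of those $r$ for which the minors
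are injective.

\sub{3.3. Finiteness of the rank.}

\stm{Lemma.} {\it If $r\le m$, then $|\phi(x)|\le(\cosh x)^{-r/2}$. In
particular, $m<\infty$.}

\stm{Proof.} Take a unit $\OO_{>n}$-fixed vector $\xi$, with $n\ge r$. Let $\nu$
be its spectral measure for the commuting family
$y_j=(Y_{1j},\dots,Y_{rj})$, $j>n$. It is the law of a sequence of vectors in
$\R^r$, invariant under orthogonal transformations of the index $j$.

By the Schoenberg--Dawid theorem \cite{Daw}, such a sequence is conditionally
independent and centered Gaussian, with a random covariance
$C=\lim N^{-1}\sum_{j\le n+N}y_jy_j^t$. The $r\times r$ minors are nonzero, so
$C$ is almost surely nondegenerate.

The spectral measure $\nu'$ of $\pi(a_x^{(n)})\xi$ is obtained from $\nu$ by
rescaling $y_{n+1}$ by the factor $e^x$. This does not change $C$. Therefore
$$|\phi(x)|=|\la\pi(a_x^{(n)})\xi,\xi\ra|\le\int\sqrt{d\nu\,d\nu'}
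=(\cosh x)^{-r/2}.$$
Since $\phi(x)\ne0$ for small $x$, the number $r$ is bounded. \qed

\smallskip

If $m=0$, then $\pi$ factors through the determinant. By admissibility it is a
multiple of $|\det|^{i\beta}$. So we assume $m\ge1$.

\sub{3.4. A Weyl system.}
Put $I=\{1,\dots,m\}$, $I'=\{m+1,\dots,2m\}$ and $J=\{j>2m\}$. Let $\GL(J)$ be
the subgroup acting on the coordinates from $J$. The matrix
$\Lambda=(Y_{ab})_{a\in I,b\in I'}$ is invertible almost everywhere on its
spectrum. Its entries commute with $\pi(\GL(J))$ and with all $Y_{aj}$,
$Y_{jb}$, where $a\in I$, $b\in I'$, $j\in J$. For $j\in J$, define vectors of
operators, both indexed by $I'$:
$$x_j=\Lambda^{-1}(Y_{aj})_{a\in I},\qquad q_j=(Y_{jb})_{b\in I'}.$$
The $x_j$ commute among themselves, and so do the $q_j$. Use the identity
$$(1+uE_{aj})(1+vE_{jb})=(1+uvE_{ab})(1+vE_{jb})(1+uE_{aj})$$
and decompose along the spectrum of $\Lambda$. We get the Weyl relations
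$$e^{iw\cdot x_j}e^{iv\cdot q_l}=
e^{i\delta_{jl}\,w\cdot v}\,e^{iv\cdot q_l}e^{iw\cdot x_j},\qquad w,v\in\R^m.$$
By the Stone--von Neumann theorem, for each finite $F\subset J$ we have
$$H=L^2\bigl((\R^m)^F\bigr)\otimes H_F.$$
Here, for $j\in F$, the operator $x_j$ is multiplication by the $j$-th variable,
and $e^{iv\cdot q_j}$ is the substitution $x_j\mapsto x_j-v$. For
$g\in\GL(F)$ put
$$\omega(g)f(x)=|\det g|^{-m/2}f(g^{-1}x).$$
These definitions agree for different $F$. They give a representation $\omega$
of $\GL(J)$ in $H$.

\stm{Lemma.} {\it For $g\in\GL(J)$ we have $\pi(g)=\omega(g)\chi(\det g)$, where
$\chi$ is a representation of the group $\R\setminus0$ commuting with the Weyl
operators.}

\stm{Proof.} Conjugation by $\pi(g)$ sends $\exp(i\sum w_j\cdot x_j)$ and
$\exp(i\sum v_j\cdot q_j)$ to the same expressions with $(g^t)^{-1}w$ and $gv$.
So does conjugation by $\omega(g)$. Thus $\omega(g)^{-1}\pi(g)$ commutes with
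the Weyl operators, and hence with $\omega$. It is therefore a representation of
$\GL(J)$.

Let $j\ne l$ lie in $J$. The minor with rows $I\cup\{j\}$ and columns
$I'\cup\{l\}$ has size $m+1$, so it vanishes. By the formula for the determinant
of a block matrix,
$$Y_{jl}=(Y_{jb})_b\,\Lambda^{-1}\,(Y_{al})_a=q_j\cdot x_l.$$
So $\pi(1+tE_{jl})$ is the substitution $x_j\mapsto x_j-tx_l$. This is
$\omega(1+tE_{jl})$. Hence $\omega^{-1}\pi$ is trivial on the matrices of
determinant 1. \qed

\sub{3.5. Vacuum vectors.}
Let $\Omega$ be a complex symmetric $m\times m$ matrix with
${\rm Re}\,\Omega>0$. Denote by $\varepsilon_\Omega$ the unit vector in
$L^2(\R^m)$ that is a positive multiple of $\exp(-\frac12x^t\Omega x)$.

\stm{Lemma.} {\it Let $n\ge2m$, and let $\eta$ be a unit $\OO_{>n}$-fixed
vector. The state given by $\eta$ on the Weyl operators with indices $j>n$ is,
in a unique way, a mixture of the product states
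$\varepsilon_\Omega\otimes\varepsilon_\Omega\otimes\cdots$.}

\stm{Proof.} By Lemma 3.4, $\omega(u)\eta=\eta$ for $u\in\OO_{>n}$ of
determinant 1. So our state on the infinite tensor product of the algebras
$B(L^2(\R^m))$ is invariant under even permutations of the factors. Adding a
distant transposition, we see that it is invariant under all finite
permutations. It is normal on each finite product.

By the Hudson--Moody theorem \cite{HM}, such a state is a unique mixture of
states $\varrho\otimes\varrho\otimes\cdots$, where $\varrho$ are density
operators. Let $u$ be a rotation of two coordinates. The mean of
${\rm tr}\,(\varrho\otimes\varrho)\omega(u)$ equals 1. Hence, for almost every
$\varrho$, all rotations fix the vectors $f\otimes f'$, where $f,f'$ are
eigenvectors of $\varrho$ with positive eigenvalues.

Let $\hat f$ be the Bargmann transform of such an $f$. It is an entire function,
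and the transform commutes with rotations. The invariance of $f\otimes f$ gives
$$\hat f(z\cos\theta)\,\hat f(z\sin\theta)=\hat f(z)\,\hat f(0).$$
Therefore $\hat f(0)\ne0$. Comparing homogeneous terms, we find that
$\log(\hat f/\hat f(0))$ is a quadratic form. Thus $f$ is proportional to some
$\varepsilon_\Omega$. In particular, $f$ and $f'$ are even. Rotation by a right
angle now gives $f\otimes f'=f'\otimes f$. So $\varrho$ has rank one. \qed

\sub{3.6. Proof of Theorem B.b.}
Let ${\cal F}_\Omega$ be the tensor product of the spaces $L^2(\R^m)$ over
$j\in J$, taken with respect to the vector $\varepsilon_\Omega$. The operators
$\omega(g)$ act in it. A real linear change of variables in $\R^m$ commutes with
them and reduces $\Omega$ to ${\rm diag}(\frac12+is_a)$. Divide functions by
$\prod_j\varepsilon_\Omega(x_j)$. Then ${\cal F}_\Omega$ becomes
$L^2(\gamma^m)$, and $\omega$ becomes $R_{\bs,\,s_1+\dots+s_m}$.

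Take $W$ from Lemma 3.1 with $d=2m$. Choose $\xi\ne0$ in the range of $W$, fixed
by some $\OO_{>n}$ with $n>2m$. Put $F=\{2m+1,\dots,n\}$. The group $\OO_{>n}$,
the representation $\chi$, and the Weyl operators with $j>n$ all act in $H_F$.
Expand $\xi$ in a basis of $L^2((\R^m)^F)$, and take a nonzero coefficient
$\eta\in H_F$. It is $\OO_{>n}$-fixed. Let $H'\subset H_F$ be the subspace
generated from $\eta$ by $\chi$ and these Weyl operators.

Apply Lemma 3.5 to the projections of $\eta$ onto the spectral subspaces of
$\chi$. By uniqueness, the mixing measures are additive in the spectral set. So
they define one measure $\nu$ on pairs consisting of a matrix $\Omega$ and a
character $\chi_0$ of $\R\setminus0$. By uniqueness of a cyclic module with a
given state, we obtain an embedding
$$L^2\bigl((\R^m)^F\bigr)\otimes H'\ \hookrightarrow\
\int^\oplus{\cal F}_\Omega\,d\nu(\Omega,\chi_0).$$
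It intertwines $\pi(g)$ with $\omega(g)\chi_0(\det g)$, for $g\in\GL(J)$. A
reflection from $\OO_{>n}$ fixes $\eta$, and each $\varepsilon_\Omega$ is even.
Hence $\chi_0(-1)=1$ almost everywhere. So the right-hand side is a direct
integral of representations $R_{\bs,\beta}$.

The left-hand side is $\GL(J)$-invariant and is not orthogonal to $\xi$.
Composing $W$ with the projection onto it, we get a nonzero intertwiner from
$\pi$ to this direct integral. It intertwines the operators $Z(x)$. So its range
is supported on the set where $\phi_{\bs,\beta}=\phi$. By 3.1, the pair
$(\bs,\beta)$ is constant on that set.

Thus $\pi$ has a nonzero intertwiner into a multiple of one $R_{\bs,\beta}$. By
Theorem B.a, the latter is a direct sum of irreducible representations
$R_{\bs,\beta,\lambda}$. So $\pi$ contains one of them and is a multiple of it.
\qed

\sub{3.7. Proof of Theorem B.a.}
We include a short proof of Olshanski's statement. Admissibility is evident, and
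(11) separates the pairs $(\bs,\beta)$. It remains to show that the commutant of
$R_{\bs,\beta}$ is generated by $\OO(\bs)$ and that every $\lambda$ occurs.

Let $L$ lie in the commutant. The $\OO_{>n}$-fixed vectors are the functions of
the $x_j^a$ with $j\le n$. The weak closure of $\OO(\infty)$ contains the
Ornstein--Uhlenbeck semigroup \cite{Nel}. Hence $L$ preserves the space
${\cal P}_n$ of polynomials in these variables, and its grading by Hermite
degree.

Put $\partial_{ja}=\partial/\partial x_j^a$, $z_{ja}=x_j^a-\partial_{ja}$ and
$w_a=\frac12+is_a$. For $i\ne j$, the matrix unit $E_{ij}$ acts on polynomials
by
$$\sum_aw_az_{ia}z_{ja}
+\sum_a\bigl(w_az_{ia}\partial_{ja}-\bar w_az_{ja}\partial_{ia}\bigr)
-\sum_a\bar w_a\partial_{ia}\partial_{ja}.$$
The three sums have degrees $2$, $0$, $-2$, so $L$ commutes with each of them.
For distinct $i,j,l$, the commutator of the middle sum with
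$\sum c_az_{ja}z_{la}$ is $\sum w_ac_az_{ia}z_{la}$. Thus $L$ commutes with
$\sum_aw_a^dz_{ia}z_{ja}$ for all $d\ge1$ and $i\ne j$.

By interpolation, $L$ commutes with $\sum_{a:\,s_a=s}z_{ia}z_{ja}$ for each $s$.
The same argument for $L^*$ gives commutation with the adjoint operators. For
$i,j\le n$ and $n\ge3$, these operators generate one copy of
$\mathfrak{sp}(2n)$ for each value of $s$.

By Howe duality (\cite{KV}, \cite{How2}), for $n\ge m$ we have
${\cal P}_n=\bigoplus_\lambda\lambda\otimes X_\lambda$. Here $\lambda$ runs over
all irreducible representations of $\OO(\bs)$, and the $X_\lambda$ are nonzero,
irreducible, pairwise nonisomorphic modules over the sum of these Lie algebras.
Our claim follows. \qed

\sect{4. Completions and matching summation}

\sub{4.1. Proof of Corollary C: the group $\Aut$.}
The inclusion $\Gms\to\Aut$ is continuous. Its image is dense: keep $g$ on
$[0,n]$ and make it measure preserving elsewhere. So a factor representation of
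$\Aut$ restricts to a multiple of some representation (4). We must decide which
of these extend.

Suppose that (4) extends. Let the density of $g$ be $t$ on a set of measure $a$
and $1$ elsewhere, and let $g$ be identical on $[0,n]$. If $n$ is big and
$a(\sqrt t-1)^2$ is small, then $g$ is close to the identity in $\Aut$. On a
unit vector of the lowest level with particles in $[0,n]$, the matrix element of
$g$ is $e^{a\psi(t)}$. As in 1.4, this gives
$$|\psi(t)|\le C(\sqrt t-1)^2.$$
Conversely, under this estimate formula (8) defines a representation of $\Aut$,
and the $T_s$ always extend.

Consider the estimate near $t=1$. Its real part is equivalent to
$\int s^2d\sigma<\infty$. Its imaginary part is then equivalent to
$c=-\int s\,d\sigma$. Away from $t=1$ it is automatic. \qed

\sub{4.2. Proof of Corollary C: the group $\GLO$.}
The subgroup $\GL(\infty)$ is dense in $\GLO$. Each neighborhood of the identity
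contains some $\OO_{>n}$. Hence the restriction of any representation is
admissible: the element of least norm in the closed convex hull of
$\pi(\OO_{>n})\xi$ is a fixed vector close to $\xi$. So Theorem B applies.

The representation $R_{\bs,0}$ is a product of representations (1), and it
extends to $\GLO$ (\cite{Sha}, \cite{Ner2}). Conversely, the matrices
${\rm diag}(1_n,e^{x/N}1_N,1,\dots)$ tend to $1$ in $\GLO$ as $N\to\infty$.
Their matrix elements on a unit $\OO_{>n}$-fixed vector of
$R_{\bs,\beta,\lambda}$ are $\phi_{\bs,\beta}(x/N)^N$. These tend to
$e^{i\beta x}$. So an extension exists only for $\beta=0$. \qed

\sub{4.3. Remark. Matching summation.}
In \cite{Ner3}, an element $g\in\Gms$ is identified with a measure
$\mathfrak P$, the image of $\mu$ under $m\mapsto(a,b,x)=(m,gm,g'(m))$. Here
$g'=p_{g^{-1}}$. In these terms, (8) reads
\begin{multline*}
\la U_{\sigma,c}(g)\e(f),\e(f')\ra=\exp\int\Bigl\{\overline{\psi(x)}
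+\int\Bigl[x^{1/2-is}f(a,s)\overline{f'(b,s)}\,+\\
+f(a,s)\overline{v_x(s)}+x\,v_{1/x}(s)\overline{f'(b,s)}\Bigr]d\sigma(s)
\Bigr\}\,d\mathfrak P(a,b,x).
\end{multline*}
Let $f$, $f'$ be step functions vanishing at the point at infinity. Then the
right-hand side makes sense for every $\curlyvee$-polymorphism $\mathfrak P$ of
\cite{Ner3}. Its Taylor coefficients in $f$, $\bar f'$ are sums over partial
matchings of two configurations, of the same shape as formula (18) of that
paper. The tensor factor in (4) adds finitely many particles, all of which must
be matched. By Theorem A, such sums give the matrix elements of every
irreducible representation of $\Gms$.

\begin{thebibliography}{99}
\footnotesize

\bibitem{Ara} H.~Araki, {\it Factorizable representation of current algebra.}
Publ. RIMS Kyoto Univ. 5 (1970).

\bibitem{DKR} A.~Danilenko, Z.~Kosloff, E.~Roy, {\it Nonsingular Poisson
suspensions.} J. Anal. Math. 146 (2022); arXiv:2002.02207.

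\bibitem{Daw} A.~P.~Dawid, {\it Extendibility of spherical matrix
distributions.} J. Multivariate Anal. 8 (1978).

\bibitem{How1} R.~Howe, {\it On a notion of rank for unitary representations of
the classical groups.} In: Harmonic analysis and group representations, Liguori,
1982.

\bibitem{How2} R.~Howe, {\it Remarks on classical invariant theory.}
Trans. Amer. Math. Soc. 313 (1989).

\bibitem{HM} R.~L.~Hudson, G.~R.~Moody, {\it Locally normal symmetric states and
an analogue of de Finetti's theorem.} Z. Wahrsch. Verw. Gebiete 33 (1976).

\bibitem{Ism} R.~S.~Ismagilov, {\it Representations of infinite-dimensional
groups.} Amer. Math. Soc., 1996.

\bibitem{KV} M.~Kashiwara, M.~Vergne, {\it On the Segal--Shale--Weil
representations and harmonic polynomials.} Invent. Math. 44 (1978).

\bibitem{Nel} E.~Nelson, {\it The free Markoff field.} J. Funct. Anal. 12
(1973).

\bibitem{Ner1} Yu.~A.~Neretin, {\it Categories of bistochastic measures, and
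representations of some infinite-dimensional groups.} Mat. Sb. 183:2 (1992).

\bibitem{Ner2} Yu.~A.~Neretin, {\it Categories of symmetries and
infinite-dimensional groups.} Oxford Univ. Press, 1996.

\bibitem{Ner3} Yu.~A.~Neretin, {\it Spreading maps (polymorphisms), symmetries
of Poisson processes, and matching summation.} arXiv:math-ph/0112046.

\bibitem{Ner4} Yu.~A.~Neretin, {\it Non-singular actions of infinite-dimensional
groups and polymorphisms.} arXiv:2301.01736.

\bibitem{Nes1} N.~I.~Nessonov, {\it A complete classification of the
representations of $\GL(\infty)$ containing the identity representation of the
unitary subgroup.} Mat. Sb. 130 (1986).

\bibitem{Nes2} N.~I.~Nessonov, {\it A complete classification of the admissible
representations of infinite-dimensional classical matrix groups, I, II.}
Mat. Fiz. Anal. Geom. 8 (2001), 9 (2002).

\bibitem{Ols} G.~I.~Olshanski, {\it Unitary representations of
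infinite-dimensional pairs $(G,K)$ and the formalism of R.~Howe.}
In: Representation of Lie groups and related topics, Gordon and Breach, 1990.

\bibitem{PS} K.~R.~Parthasarathy, V.~S.~Sunder, {\it Exponentials of indicator
functions are total in the boson Fock space.} In: Quantum probability
communications X, World Scientific, 1998.

\bibitem{Sca} R.~Scaramuzzi, {\it A notion of rank for unitary representations
of general linear groups.} Trans. Amer. Math. Soc. 319 (1990).

\bibitem{Sha} D.~Shale, {\it Linear symmetries of free boson fields.}
Trans. Amer. Math. Soc. 103 (1962).

\bibitem{Tak} Y.~Takahashi, {\it Absolute continuity of Poisson random fields.}
Publ. RIMS Kyoto Univ. 26 (1990).

\bibitem{VGG} A.~M.~Vershik, I.~M.~Gelfand, M.~I.~Graev, {\it Representations of
the group of diffeomorphisms.} Russian Math. Surveys 30:6 (1975).

\end{thebibliography}

\end{document}
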